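\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{fact}[lemma]{Fact}
\newtheorem{theorem}{Theorem}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\F}{{\mathbb F}}
\newcommand{\RP}{{\mathbb{RP}}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cF}{{\mathcal F}}
\newcommand{\cd}{\operatorname{cd}}
\newcommand{\Int}{\operatorname{int}}

\begin{document}

\title{Hyperbolic Hadamard theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A hypersurface in $\RP^n$ is $(k,l)$-hyperbolic if its second quadratic form is everywhere non-degenerate, with $k$ squares of one sign and $l$ of the other. We prove that, for $l>2k$, a closed connected embedded hypersurface of this kind is isotopic to a quadric (topologically, if $n=5$) and touches each of its tangent hyperplanes at a single point. The same is proved for surfaces in $\RP^3$. Cartan's isoparametric hypersurfaces show that the inequality cannot be weakened to $l\geq 2k$. In particular, in Lorentzian signature the quadric is the only topological model in every dimension except $n=4$.
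\end{abstract}

\section{Introduction}

In 1897 J. Hadamard \cite{Ha} proved that a closed surface of positive curvature in three-space bounds a convex body. The theorem has a projective form: a closed connected hypersurface in $\RP^n$, $n\ge3$, with definite second quadratic form misses a hyperplane and is convex in its complement, see \cite{Ar}. Two corollaries make no reference to convexity. The hypersurface is isotopic to a quadric, and no hyperplane is tangent to it at two different points.

V. I. Arnold \cite{Ar} asked what survives when the form is indefinite. Let $1\le k\le l$ and $n=k+l+1$. A hypersurface in $\RP^n$ is called \textit{$(k,l)$-hyperbolic} if its second quadratic form has, at every point, $k$ squares of one sign and $l$ of the other. The model is the quadric
\begin{equation}\label{Quad}
|x'|=|x''|,\qquad x'\in\R^{k+1},\quad x''\in\R^{l+1}.
\end{equation}
It separates a projective $k$-plane from a projective $l$-plane, and Arnold conjectured that every closed connected $(k,l)$-hyperbolic hypersurface does so. A. Khovanskii and D. Novikov proved this for boundaries of convex-concave bodies in $\RP^3$ \cite{KN1}, and obtained an affine version for hypersurfaces asymptotic to a quadratic cone \cite{KN2}. In the first case a pencil of convex sections is given in advance, and in the second the behaviour at infinity is.

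V. Ovsienko and S. Tabachnikov \cite{OT} treated closed hyperbolic surfaces in $\RP^3$ as two-dimensional counterparts of ovals and looked for an analog of the six-vertex theorem. They observed that such a surface is a torus; their global results concern small perturbations of the hyperboloid. Behind both problems lies a more basic one, for which we know of no published answer in any indefinite signature.
\begin{itemize}
\item {\it Does a closed hyperbolic hypersurface look like a quadric?}
\end{itemize}

Throughout the paper, $M\subset\RP^n$ is a smooth closed connected embedded $(k,l)$-hyperbolic hypersurface. We show that both corollaries of Hadamard's theorem persist in a wide range of signatures:

\smallskip
\noindent\textit{If $l>2k$, or if $k=l=1$, then $M$ is isotopic to the quadric (\ref{Quad}), and every tangent hyperplane touches $M$ at exactly one point.}
\smallskip

\noindent
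This is the content of Theorems \ref{DualThm}, \ref{IsoThm} and \ref{SurfThm}. The isotopy is smooth, except that for $n=5$ we obtain only a topological one. The statement about tangent hyperplanes says that the projectively dual hypersurface is again embedded.

A restriction on the signature is necessary. Cartan's hypersurfaces \cite{Ca} give non-standard examples with $l=2k$ for $k=1,2,4,8$, and in signature $(3,3)$ there are infinitely many topological types, see Section \ref{Ex}. For $k=1$ the answer is therefore complete: \textit{every closed connected embedded hypersurface of Lorentzian signature in $\RP^n$ is topologically isotopic to a quadric if and only if $n\neq4$.} The bound and the four borderline examples resemble those in F. Zak's theory of linear normality and Severi varieties \cite{Za}, although we use no algebraic geometry.

For surfaces, our result should be compared with the theorems of H. B. Lawson \cite{La} and A. Ros \cite{Ro}: an embedded minimal surface in $S^3$ is unknotted, and every great sphere cuts it into two pieces. We deduce the projective versions of these properties from the sign of the curvature alone. In the sphere this sign does not suffice, see Section \ref{Ex}.

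The proof studies the part of the hypersurface that faces a given point, as the point moves. This part changes only when the point crosses the hypersurface. Thus, if the hypersurface is embedded, we get a family of spaces over the sphere with very few singularities, and the topology of its total space is known. Two tools are borrowed: the second variation argument of T. Frankel \cite{Fr}, in the form that yields connectivity theorems (cf.\ \cite{FMR}), and the idea of the Radon transform of sheaves (see \cite{KS}), whose Euler characteristic version goes back, in this subject, to Arnold and Viro (see \cite{KN2}).

Our results are topological. We do not construct the linear subspaces of Arnold's conjecture, our isotopies need not preserve hyperbolicity, and we prove no classification for $k\le l\le 2k$ other than for $k=l=1$.

\section{Local analysis}

In this section we fix the notation and describe two families of spaces associated with $M$.

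\subsection{Hyperbolic hypersurfaces and their duals:\\ definitions and simple properties}

We work on the unit sphere $S^n\subset\R^{n+1}$. Let $N$ be a component of the preimage of $M$. Since $M$ is embedded, either $-N=N$, or $N$ and $-N$ are disjoint. Let $\nu$ be a unit normal field on $N$ and
$$
h(u)=\langle d\nu(u),u\rangle
$$
the second quadratic form. Choose the sign of $\nu$ so that $h$ has $l$ positive and $k$ negative squares. The hypersurface $N$ divides $S^n$ into two closed domains $K$ and $V$, named so that $\nu$ points into $V$. For the quadric (\ref{Quad}), $K=\{|x''|\le|x'|\}$ is a neighbourhood of a great $k$-sphere and $V$ is a neighbourhood of a great $l$-sphere.

\begin{fact}\label{DualFact}
The Gauss map $\nu:N\to S^n$ is an immersion. The vector $x$ is normal to it at $\nu(x)$, and the corresponding second quadratic form is again $h$.
\end{fact}

\noindent Indeed, $d\nu$ is an automorphism of $T_xN$, and $\langle d\nu,dx\rangle$ is symmetric in $x$ and $\nu$. The image of the Gauss map in the projective space is the \textit{dual hypersurface} $M^*$.

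Denote by $H_\xi$ the closed hemisphere $\{y:\langle\xi,y\rangle\ge0\}$.

\begin{fact}\label{HemiFact}
Let $\partial H_\xi$ be tangent to $N$ at $x$. If $\nu(x)=\xi$, then pushing $N$ near $x$ through $\partial H_\xi$ in the direction $\nu$ attaches a $k$-handle to $K\cap H_\xi$. So does moving $\xi$ through $\nu(x)$ in the direction $x$. If $\nu(x)=-\xi$, these operations do not change the homotopy type.
\end{fact}

\noindent Indeed, in suitable local coordinates $(u,t)$ the set $K\cap H_\xi$ is $\{0\le t\le c-h(u)\}$ in the first case and $\{t\ge\max(0,c+h(u))\}$ in the second, and $c$ passes through zero.

We use local systems of arbitrary abelian groups. We write $\cd X\le d$ if the cohomology of $X$ with coefficients in every local system vanishes above degree $d$. For subsets $X\subset N$, only local systems restricted from $N$ are considered. For a finite complex, this condition is equivalent to the same one for homology.

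\subsection{The part of the hypersurface that faces a point}

For $z\in S^n$ put
$$
\varphi_z(x)=\langle\nu(x),z\rangle,\qquad A_z=\{x\in N:\varphi_z(x)\ge0\}.
$$
Let $E=\{(z,x):x\in A_z\}$, with projections $p(z,x)=z$ and $q(z,x)=x$. The fibres of $q$ are hemispheres, so $q:E\to N$ is a homotopy equivalence.

\begin{lemma}\label{WallLem}
The map $p$ is a fibration over the complement of $N\cup(-N)$. When $z$ crosses $N$ into $V$, a $k$-handle centered at $z$ is attached to $A_z$. When $z$ crosses $-N$ into $-K$, an $l$-handle centered at $-z$ is attached. At the moment of crossing, $A_z$ has the homotopy type that includes the handle.
\end{lemma}

\begin{proof}
Since $d\nu$ is invertible, $x$ is a critical point of $\varphi_z$ if and only if $z$ is a linear combination of $x$ and $\nu(x)$. If also $\varphi_z(x)=0$, then $z=\pm x$. Differentiating $\langle\nu,x\rangle=0$ twice, one finds that the Hessian of $\varphi_{\pm x}$ at $x$ is $\mp h$. For $z=\pm(x\cos t+\nu(x)\sin t)$ the critical value at $x$ is $\pm\sin t$. The statement now follows from Morse theory.
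\end{proof}

If $-N=N$ and $k\ne l$, then $-K=K$, and the two events of the lemma occur together: one handle appears and the other disappears.

Given a local system $\cL$ on $N$, let $\cH^j$ be the $j$-th direct image under $p$ of $q^*\cL$. This is a sheaf on $S^n$ with stalks $H^j(A_z;\cL)$. By Lemma \ref{WallLem}, for $j>k$ it is locally constant on $\Int(-V)$ and on $-K$.

We will need three fibrations. Fix $0<\delta\ll\varepsilon\ll1$, and for $z\in N$ put $z_\pm=z\cos\delta\pm\nu(z)\sin\delta$.
\begin{itemize}
\item $E_C\to N$ has fibres $C=\{x:\varphi_z(x)\ge\varepsilon\}$.
\item $E_B\to N$ has fibres $B=A_{z_+}$.
\item $E_A\to K$ is the restriction of $p$ to $K$ with a $\delta$-collar removed; we identify this domain with $K$. Its fibre is $A=A_{z_-}$.
\end{itemize}
In all three cases $p$ denotes the projection to the base, and $q$ the map to $N$ that is the inclusion on each fibre. We have $E_C\subset E_B$ and $E_C\subset E_A$. If $k\neq l$ then, up to homotopy,
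\begin{equation}\label{ABC}
B=C\cup e^k,\qquad
A=\begin{cases}C\cup e^l&\text{if }-N=N,\\ C&\text{otherwise.}\end{cases}
\end{equation}
Finally, $z\in A_{z_+}$ for $z\in N$. Hence $E_B$ has a section $s$ with $q\circ s=\mathrm{id}$.

\section{Homology of the two sides}\label{Hom}

Here and in Sections \ref{Dual} and \ref{Iso} we assume that $l>2k$. In particular, $l\ge k+2$ and $n\ge5$. In this section we show that $K$ and $V$ are homology spheres modulo 2.

\subsection{Double normals}

We use Morse theory on compact manifolds with corners in the following form, see \cite{GM}. The sublevel set of a Morse function changes its homotopy type only at those critical points of its restrictions to the strata where the function increases in every inward normal direction. At such a point a cell is attached whose dimension is the index of the restriction.

\begin{lemma}\label{FrLem}
(i) $V$ is simply connected.

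(ii) Either $-K=K$, or $K$ and $-K$ are disjoint.

(iii) $\cd K\le2k$, and $\pi_1(N)\to\pi_1(K)$ is onto.
\end{lemma}

\begin{proof}
Consider $f(x,y)=\langle x,y\rangle$ on $K\times K$ and on $V\times V$. Apart from the pairs $y=\pm x$, its critical points lie on the stratum $N\times N$. They are the pairs joined by an arc of length $d<\pi$ that is normal to $N$ at both ends. The only ones that matter, for $f$ on $K\times K$ and for $-f$ on $V\times V$, are those where the arc enters $K$ at both ends.

At such a pair $T_xN=T_yN$. Move $x$ and $y$ along geodesics of $N$ with the same initial velocity $u$. Then
\begin{equation}\label{SecVar}
f''=2(1-\cos d)|u|^2+\bigl(h_x(u)+h_y(u)\bigr)\sin d .
\end{equation}
Two $l$-dimensional subspaces of a $(k+l)$-dimensional space meet in dimension at least $l-k$. So the Hessian of $f$ on $N\times N$ is positive on a subspace of dimension $l-k$.

Along the antidiagonal $y=-x$, the function $f$ on $S^n\times S^n$ has a minimum, non-degenerate in the $n$ normal directions. Hence, at a critical point near the antidiagonal on a stratum of codimension $c\le2$, the Hessian is positive on a subspace of dimension $n-c$. Both estimates persist when $f$ is perturbed to a Morse function outside a small neighbourhood of the diagonal $\Delta$.

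(i) Applying this to $-f$, we see that $V\times V$ is obtained from a small neighbourhood of $\Delta$ by attaching cells of dimension at least $\min(l-k,n-2)\ge2$. So the diagonal map $\pi_1(V)\to\pi_1(V)\times\pi_1(V)$ is onto, and $\pi_1(V)$ is trivial.

(ii) If $N$ and $-N$ are disjoint, then either $K\cap(-K)$ or $V\cap(-V)$ is empty. In the second case formula (\ref{SecVar}) applies to a closest pair of points of $V$ and $-V$, and shows that this pair is not closest.

(iii) The relevant critical points of $f$ on $K\times K$ have index at most $2(n-1)-(l-k)=n+2k-1$, and those near the antidiagonal have index at most $n$. Therefore $K\times K\setminus\Delta$ has no homology above degree $n+2k-1$, with any local coefficients. Let $\cL$ be a local system on $K$, pulled back to $K\times K$ from the first factor. The Thom isomorphism gives an exact sequence
$$
H_{n+j}(K\times K;\cL)\to H_j(K;\cL)\to H_{n+j-1}(K\times K\setminus\Delta;\cL).
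$$
Let $j$ be the top degree in which $H_j(K;\cL)\ne0$. The first group vanishes, because $K$ is homotopy equivalent to a complex of dimension $n-1$. Hence $j\le2k$.

Finally, by duality, $H_1(K,N;\cL)=H^{n-1}(K;\cL)=0$ for $\cL=\Z[\pi_1(K)]$. So the preimage of $N$ in the universal cover of $K$ is connected.
\end{proof}

\subsection{A gap in cohomology}

\begin{proposition}\label{GapProp}
One has $\cd B\le k$ and $\cd C\le k$. For every local system $\cL$ on $N$, the restriction $H^j(N;\cL)\to H^j(B;\cL)$ is bijective for $j\le k$, and
\begin{equation}\label{Gap}
H^j(N;\cL)=0\qquad\text{for }k<j<l.
\end{equation}
With constant coefficients, $H^j(K)=H^j(N)$ for $j\le k$ and $H^j(K)=0$ for $j>k$. The domain $V$ is $(l-1)$-connected.
\end{proposition}

\begin{proof}
Fix $\cL$ and put $U=\Int(-V)$. For $j>k$, the sheaf $\cH^j$ is constant on $U$, by Lemma \ref{FrLem}(i). Suppose that one of these sheaves is non-zero on $U$, and let $d>k$ be the largest such $j$. The Leray spectral sequence with compact supports gives
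$$
H_c^{n+d}(p^{-1}(U);q^*\cL)=H^n_c(U;\cH^d)\ne0.
$$
Since $E\simeq N$ has no cohomology in degree $n+d$, the complementary closed set $p^{-1}(-K)$ must have cohomology in degree $n+d-1=k+l+d$.

Up to homotopy, $p^{-1}(-K)$ is a fibration over $-K$ whose fibre has no cohomology above degree $\max(d,l)$; if $-N=N$, a bundle of $k$-cells over $N$ is attached to it. By Lemma \ref{FrLem}(iii), it has no cohomology above degree
$$
\max(2k+d,\ 2k+l,\ n-1+k).
$$
Each of these numbers is less than $k+l+d$. This contradiction shows that $\cd A_z\le k$ for all $z\in U$.

For $z\in N$, both $z_+$ and $-z_+$ belong to $U$, by Lemma \ref{FrLem}(ii). Hence $B$ and $B'=A_{-z_+}$ have $\cd\le k$, and so does $C$, by (\ref{ABC}). The sets $B$ and $B'$ cover $N$ and meet along their common boundary. By duality,
$$
H^j(N,B;\cL)=H_{k+l-j}(B';\cL)=0\qquad\text{for } j<l.
$$
This gives the statement about the restriction, and (\ref{Gap}).

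With constant coefficients, $H^j(N)=H^j(K)\oplus H^j(V)$ for $0<j<n-1$. So $H^j(K)=0$ for $k<j<l$, and hence for all $j>k$, because $\cd K\le 2k<l$. By Alexander duality, the reduced homology of $V$ vanishes below degree $l$. The remaining claims follow.
\end{proof}

\subsection{Products}

The gap (\ref{Gap}) is longer than the dimension of the fibre $B$. This has the following consequence:
\begin{equation}\label{Sweep}
q^*\beta=p^*\beta\quad\text{on }E_B,\qquad\text{for every }\beta\in H^l(N;\Z).
\end{equation}
Indeed, $B$ is connected, and $H^{l-j}(N;H^j(B))=0$ for $1\le j\le k$. So $q^*\beta=p^*\beta'$ for some $\beta'$, and the section $s$ shows that $\beta'=\beta$. The next proof plays this identity off against the fact that $E_C$ also lies in $E_A$.

\begin{proposition}\label{ModProp}
One has $-N=N$. Modulo 2, the fibre $C$ is acyclic, and $K$, $V$, $N$ have the homology of $S^k$, $S^l$, $S^k\times S^l$, respectively.
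\end{proposition}

\begin{proof}
All coefficients are in $\F=\Z/2$. Put $R=H^*(N)$, and identify $T=H^*(B)$ with the part of $R$ of degree at most $k$.

We first describe the cohomology of the three fibrations. By the Leray--Hirsch theorem, $H^*(E_B)=R\otimes T$, where $a\otimes\gamma$ stands for $p^*a\cdot q^*\gamma$. By (\ref{ABC}), $H^*(E_B,E_C)$ is a free $R$-module on a Thom class of degree $k$. Let $\Theta\in R\otimes T$ be the image of this class. Then
\begin{equation}\label{Ker}
\ker\bigl(H^*(E_B)\to H^*(E_C)\bigr)=(R\otimes1)\,\Theta .
\end{equation}

For $j\le k$ we have $H^j(A)=H^j(C)$. The exact sequence of $(B,C)$ shows that, as a local system on $N$, this is an extension of constant systems. Since $\pi_1(N)\to\pi_1(K)$ is onto, the same holds on $K$. By Proposition \ref{GapProp}, these systems have no cohomology on $K$ above degree $k$, so they contribute to $H^*(E_A)$ only in degrees at most $2k<l$. The only other non-zero group can be $H^l(A)$. Therefore, in degrees at least $l$,
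\begin{equation}\label{EA}
H^*(E_A)=\begin{cases}p^*H^*(K)\cdot w,\quad \deg w=l,&\text{if }-N=N,\\ 0&\text{otherwise.}\end{cases}
\end{equation}

Let $m$ be the least degree greater than $k$ with $R^m\neq0$. By (\ref{Gap}), $m\ge l$. Take a non-zero $\beta\in R^m$. We have $H^m(E_B)=R^m\otimes1$, so $q^*\beta=p^*\beta$ on $E_B$, as in (\ref{Sweep}). This class is non-zero on $E_C$, by (\ref{Ker}), because $R^{m-k}=0$. Since $E_C\subset E_A$, the class $q^*\beta$ is non-zero on $E_A$. By (\ref{EA}), $-N=N$.

If $m>l$, then $H^l(E_B)=0$ and $H^{l+1}(E_B,E_C)=R^{l+1-k}=0$, so that $H^l(E_C)=0$. Then $w$ vanishes on $E_C$, and by (\ref{EA}) so does $q^*\beta$, which is false. Hence $m=l$. We have seen that $q^*:R^l\to H^l(E_A)=\F w$ is injective. So $R^l=\F\beta$ and $w=q^*\beta$. By Poincar\'e duality, $T^k$ is one-dimensional.

Now let $\gamma\in T^j$ be non-zero, $1\le j\le k$. By (\ref{EA}), $q^*(\beta\gamma)=p^*a\cdot q^*\beta$ on $E_A$, for some $a\in H^j(K)$. Restrict this to $E_C$, where $q^*\beta=p^*\beta$, and use (\ref{Ker}):
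$$
\beta\otimes\gamma+a\beta\otimes1=(r\otimes1)\,\Theta,\qquad r\in R^{l+j-k}.
$$
The left hand side is non-zero, so $r\ne0$. If $j<k$, this contradicts (\ref{Gap}). Hence $T=T^0\oplus T^k$. For $j=k$, the equation shows that $\Theta$ has a non-zero component in $R^0\otimes T^k$. This means that $H^k(B,C)\to H^k(B)$ is an isomorphism, so $C$ is acyclic. The statements about $K$, $V$ and $N$ follow from Proposition \ref{GapProp} and duality.
\end{proof}

\section{The dual hypersurface:\\ absence of bitangent hyperplanes}\label{Dual}

So far we have looked at $N$ from points. We now pass to hyperplanes, by letting the point vary over a hemisphere.

\begin{theorem}\label{DualThm}
If $l>2k$, then every tangent hyperplane of $M$ is tangent to it at exactly one point. Thus $M^*$ is an embedded $(k,l)$-hyperbolic hypersurface.
\end{theorem}

\begin{proof}
The coefficients are again in $\F$. For a closed set $X$, let $\F_X$ be the constant sheaf on $X$ extended by zero. By Lemma \ref{WallLem} and Proposition \ref{ModProp}, the only non-zero direct images are
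$$
\cH^0=\F_{S^n},\qquad \cH^k=\F_V,\qquad \cH^l=\F_K .
$$
The way in which the last two are glued in the complex $Rp_*\F$ is described by an element of
$$
\mathrm{Ext}^{l-k+1}(\F_K,\F_V)=H^{l-k+1}(V,V\setminus K)=0;
$$
the group vanishes because $V\setminus K$ is the interior of $V$. So there is an exact triangle
\begin{equation}\label{Tri}
\F_{S^n}\to Rp_*\F\to\F_V[-k]\oplus\F_K[-l].
\end{equation}

Let $H=H_\xi$ be a hemisphere whose boundary is transversal to $N$. The fibres of $q:p^{-1}(H)\to N$ are the lunes $H_\xi\cap H_{\nu(x)}$, which are contractible since $\nu(x)\neq-\xi$. Hence $p^{-1}(H)$ has the cohomology of $N$. Taking the cohomology of (\ref{Tri}) over $H$, we obtain
\begin{equation}\label{Inv}
H^j(N)=H^{j-k}(V\cap H)\oplus H^{j-l}(K\cap H),\qquad j>0.
\end{equation}
The left hand side has one class in each of the degrees $k$, $l$, $k+l$. The sets $K$ and $V$ are centrally symmetric, so both meet $H$; this accounts for the first two classes. Therefore $K\cap H$ has the cohomology of a point or of $S^k$. In particular, $\chi(K\cap H)$ can take only two values.

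Suppose now that the hyperplane $\partial H_\xi$ is tangent to $M$ at exactly $m$ points. Each of them has one lift $x_i\in N$ with $\nu(x_i)=\xi$. Push $M$ slightly off the hyperplane near each of these points, to one side or the other, independently. We obtain $2^m$ embedded $(k,l)$-hyperbolic hypersurfaces transversal to the hyperplane, and the preceding paragraph applies to each. By Fact \ref{HemiFact}, $\chi(K\cap H_\xi)$ takes $m+1$ different values on them. Hence $m\le1$. The last assertion follows from Fact \ref{DualFact}.
\end{proof}

\section{Isotopy to the quadric}\label{Iso}

Since $M^*$ is embedded, the results of Section \ref{Hom} apply to it as well. We use this to determine the homotopy type of $K$.

\begin{lemma}\label{ConnLem}
One has $\cd K\le k$, and the pair $(K,N)$ is $l$-connected.
\end{lemma}

\begin{proof}
Let $\check K$ and $\check V$ be the sides of $\nu(N)$, named by the same rule as $K$ and $V$. Consider the space
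$$
Y=\{(\xi,y)\in S^n\times K: y\in H_\xi\}\simeq K
$$
and its projection to $S^n$, with fibres $K\cap H_\xi$. By Facts \ref{DualFact} and \ref{HemiFact}, the homotopy type of the fibre changes only on $\nu(N)$, where a $k$-handle is attached as $\xi$ enters $\check V$.

Let $\cL$ be a local system on $K$, and let $\cF^j$ be the direct image sheaves, with stalks $H^j(K\cap H_\xi;\cL)$. They are constant on $S^n$ for $j\ne k-1,k$. They vanish for $j>k$, since otherwise the top one would give $H^{n+j}(Y;\cL)\neq0$.

On $\check V$ all the sheaves $\cF^j$ are constant, and $\check V$ is $(l-1)$-connected. So the part of $Y$ over $\check V$ has no cohomology in the degrees strictly between $k$ and $l$. On the complement,
$$
H^i_c(\Int\check K;\cF^j)=H_{n-i}(\check K;\cF^j).
$$
This group vanishes for $i\le l-k$, by Lemma \ref{FrLem}(iii). If $j\le k-2$, it vanishes for $i\le l$, by Proposition \ref{GapProp}. So it vanishes whenever $i+j<l$. We conclude that $H^i(K;\cL)=0$ for $k<i<l$. Since $\cd K\le2k<l$, we get $\cd K\le k$.

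Next, let $\cL$ be a local system on $N$. By (\ref{ABC}) and Proposition \ref{GapProp}, $H^l(A;\cL)=H^l(A,C;\cL)$. These groups form a local system on $K$. Its restriction to $N$ is the image of $\cL$ under the antipodal map, twisted by the orientation of the handle. Every local system on $N$ arises in this way, so every local system on $N$ extends to $K$. Hence $\pi_1(N)\to\pi_1(K)$ is injective, and by Lemma \ref{FrLem}(iii) it is an isomorphism. By duality, $H_i(K,N;\Z[\pi_1(K)])=0$ for $i\le l$, and the Hurewicz theorem completes the proof.
\end{proof}

\begin{proposition}\label{SphProp}
The domain $K$ is homotopy equivalent to $S^k$.
\end{proposition}

\begin{proof}
The group $H_{l+1}(K,N;\Z)=H_l(V;\Z)$ has rank one, by Proposition \ref{ModProp}. By Lemma \ref{ConnLem}, its elements are represented by discs. So there exist a class $\beta\in H^l(N;\Z)$ and a map $\sigma:S^l\to N$, null-homotopic in $K$, with $\beta(\sigma)=1$.

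Let $X\to S^l$ be the pull-back of $E_C$ by $\sigma$. The fibration $E_A$ is trivial over a disc spanning $\sigma$, so the map $q:X\to N$ factors, up to homotopy, through a single fibre $A$. We have $\cd A\le l$. Hence, for every local system $\cL$ on $N$ and every $\gamma\in H^j(N;\cL)$ with $j\ge1$, formula (\ref{Sweep}) gives
$$
0=q^*(\beta\gamma)=p^*\beta\cdot q^*\gamma\qquad\text{on } X.
$$
Up to sign, the right hand side is the image of $\gamma|_C$ under the map $H^j(C;\cL)\to H^{l+j}(X;\cL)$ of the Wang sequence. This map is injective, because $H^{l+j-1}(C;\cL)=0$. Therefore
\begin{equation}\label{Zero}
\gamma|_C=0\qquad\text{for every }\gamma\in H^j(N;\cL),\ j\ge1.
\end{equation}

Put $\pi=\pi_1(N)=\pi_1(K)$. The fibre $C$ is connected; let $G$ be the image of $\pi_1(C)$ in $\pi$. Apply (\ref{Zero}) to the cocycle $g\mapsto g-1$ with values in the augmentation ideal of $\Z[\pi]$. It gives a $G$-invariant element of $\Z[\pi]$ of augmentation 1, so $G$ is trivial. By Proposition \ref{GapProp} in degree zero, $\pi_1(B)\to\pi$ is onto. Since $B=C\cup e^k$, the group $\pi$ is trivial if $k\ge2$ and cyclic if $k=1$.

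Over any field, $H^j(K)=H^j(B)$ for $j\le k$. By (\ref{Zero}), in positive degrees this group is the image of $H^j(B,C)$. So it vanishes for $0<j<k$, and it is at most one-dimensional for $j=k$. The $k$-th Betti number of $K$ equals one, so $K$ has the integral homology of $S^k$. If $k\ge2$, we are done. If $k=1$, then $\pi=\Z$, and the universal cover of $K$ is contractible because $\cd K\le1$.
\end{proof}

We will use the $s$-cobordism theorem. The Whitehead groups of $\Z$ and $\Z/2$ vanish, so a smooth $h$-cobordism of dimension at least 6 with one of these fundamental groups is a product \cite{Mi}. One of dimension 5 with fundamental group $\Z$ is topologically a product \cite[Theorem 7.1A]{FQ}.

\begin{theorem}\label{IsoThm}
If $l>2k$, then $M$ is ambient isotopic to the quadric (\ref{Quad}). The isotopy is smooth for $n\ge6$ and topological for $n=5$.
\end{theorem}

\begin{proof}
Let $K_0=K/\pm$ be the side of $M$ covered by $K$. Since $K$ is $(k-1)$-connected, there is an odd map $S^k\to K$. By the Gysin sequence, the mod 2 cohomology of $K_0$ is that of $\RP^k$, generated by the class of the double cover. It follows that the map has odd degree. The antipodal map has no fixed points, so by the Lefschetz formula it acts on $H_k(K;\Z)$ by $(-1)^{k+1}$, just as on $H_k(S^k;\Z)$. Changing our map on two opposite hemispheres, we can therefore change its degree by any even number. Making the degree equal to one, we obtain a homotopy equivalence $\RP^k\to K_0$.

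Any two odd maps $S^k\to S^n$ are homotopic through odd maps. So our homotopy equivalence is homotopic in $\RP^n$ to a linear embedding. Since $n\ge2k+2$, by general position we may take it to be an embedding, and it is then isotopic to a linear one.

After an ambient isotopy, then, $K_0$ contains a linear $\RP^k$ in its interior as a deformation retract. A thin tube around this subspace is bounded by a quadric $Q$ projectively equivalent to (\ref{Quad}). Let $W$ be the region between $Q$ and $M$. The subspace has codimension $l+1\geq3$, so $Q$, $W$ and $K_0$ have the same fundamental group. By Lemma \ref{ConnLem}, so does $M$. Excision in the universal cover shows that $Q\to W$ is a homotopy equivalence, and by duality so is $M\to W$. Thus $W$ is an $h$-cobordism with fundamental group $\pi_1(\RP^k)$. It is a product, and this gives the isotopy.
\end{proof}

\section{Surfaces in $\RP^3$:\\ contours and plane sections}

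For $k=l=1$, Lemma \ref{FrLem} is not available. We replace it with a degree argument, and we work directly in $\RP^3$.

\begin{theorem}\label{SurfThm}
Let $M\subset\RP^3$ be a closed connected embedded hyperbolic surface.

(i) Every tangent plane is tangent to $M$ at one point, and meets $M$ in two non-contractible simple closed curves of the plane that cross at this point only. Every other plane meets $M$ in a single oval, not necessarily convex.

(ii) $M$ is smoothly isotopic to the hyperboloid.
\end{theorem}

The surface $M$ carries a Lorentzian metric, so $\chi(M)=0$. A one-sided closed surface in $\RP^3$ has odd Euler characteristic \cite{BW}. Hence $M$ is a torus dividing $\RP^3$ into two closed domains, which we now denote by $K$ and $V$. Since $\pi_1(\RP^3)$ is finite, van Kampen's theorem shows that $\pi_1(M)$ does not inject into both. We choose the notation so that $\pi_1(M)\to\pi_1(K)$ has a kernel.

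We call a circle on $M$ \textit{trivial} if it is contractible in $M$. Consider a closed curve on $M$, possibly disconnected, whose only singularity is one node. The component containing the node consists of two loops.

\begin{fact}\label{NodeFact}
There are two possibilities.

(a) The loops cross at the node. Then each of the two resolutions turns them into one non-trivial circle, and all other components are trivial.

(b) The loops form a figure eight. Then one resolution gives one circle and the other gives two. Either exactly one of these three circles is trivial, or all three are.
\end{fact}

\noindent Indeed, in case (a) the loops form a basis of $H_1(M)$ and their complement is a disc. In case (b) the three circles bound a pair of pants, and disjoint non-trivial circles on a torus are parallel.

The \textit{contour} $\Gamma_z$ of a point $z\in\RP^3$ is the set of $x\in M$ whose tangent plane contains $z$. Let $Z=\{(z,x):x\in\Gamma_z\}$, with projections $p$ and $q$ as before. This is an $\RP^2$-bundle over $M$, so it is connected. By the proof of Lemma \ref{WallLem}, $\Gamma_z$ is smooth for $z\notin M$. For $z\in M$ it has one node, at $z$, and the two resolutions are the contours of the nearby points of $K$ and $V$.

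\begin{lemma}\label{ContLem}
For $z\in M$, the contour consists of two circles crossing once. For $z\notin M$, it is a single non-trivial circle.
\end{lemma}

\begin{proof}
Remove a thin collar of $M$. The pairs $(z,c)$, where $c$ is a trivial component of $\Gamma_z$, form finite coverings $\hat K$ and $\hat V$ of what is left of $K$ and $V$; they may be disconnected or empty. The map $q$ is defined on the circle bundles over $\hat K$ and $\hat V$ with fibres $c$, and it is null-homotopic on each fibre. Since $M$ is aspherical, it induces a map $f:\hat K\sqcup\hat V\to M$, defined up to homotopy. Every boundary torus of $\hat K$ contains an essential loop that is contractible in $\hat K$. So $f$ has degree zero on it.

Call a boundary torus \textit{active} if its circles come from the resolution of the node, and \textit{passive} otherwise. Passive circles continue across the collar. Hence $f$ has degree zero on the passive tori of $\hat V$ too. On an active torus, the circle $c$ passes close to $z$ along one or two arcs. After passing to a double cover, we can choose a point of $c$ near $z$ continuously. So $f$ induces the same map on $\pi_1$ as the projection of this torus to $M$, and it has non-zero degree there. In particular, $\hat K$ has no active tori.

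The alternative in Fact \ref{NodeFact} is the same for all $z\in M$, by continuity. In case (b), it follows that $\hat V$ has exactly one active torus. Then $f$ has non-zero total degree on $\partial\hat V$, which is impossible. So we are in case (a). Now no trivial circle comes from a node, so the trivial components of all contours fill an open and closed proper subset of $Z$. This subset is empty.
\end{proof}

\begin{lemma}\label{SectLem}
If a plane $P$ is transversal to $M$, then no component of $M\cap P$ is trivial.
\end{lemma}

\begin{proof}
Let $\cL$ be the real local system of rank one on $M$ with holonomies 2 and 3 along two basic loops. It is non-trivial on every non-trivial circle. By Lemma \ref{ContLem}, $H^*(\Gamma_z;\cL)=0$ for $z\notin M$. For $z\in M$ this cohomology is one-dimensional, lies in degree 1, and forms a local system $\cH$ on $M$. The Leray spectral sequence gives
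$$
H^1(p^{-1}(P);q^*\cL)=H^0(M\cap P;\cH).
$$
On the other hand, $q:p^{-1}(P)\to M$ is a circle bundle: its fibre over $x$ is the line in which $P$ meets the tangent plane at $x$. The system $\cL$, even when twisted by signs, has no cohomology on $M$, so the left hand side vanishes. A trivial component of $M\cap P$ would contribute to the right hand side.
\end{proof}

\begin{proof}[Proof of Theorem \ref{SurfThm}]
(i) Let a plane $P$ be tangent to $M$ at exactly $m\ge1$ points. Pushing $M$ slightly near these points, we realize all $2^m$ resolutions of $M\cap P$ as transversal sections of embedded hyperbolic surfaces. By Lemma \ref{SectLem}, none of them has a trivial component. So switching the resolution of one node is always of type (a) in Fact \ref{NodeFact}, and every resolution is a single circle. This circle is two-sided in $P$, so $K\cap P$ is a disc or a M\"obius band, and $\chi(K\cap P)$ is 1 or 0. But joining the two sectors of $K$ at a node lowers $\chi(K\cap P)$ by one. Hence $m=1$.

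Thus $M\cap P$ consists of two circles crossing once. Their intersection number in $P$ is odd, so both are non-contractible in $P$. Any transversal plane can be moved through transversal planes until it is nearly tangent, so it meets $M$ in a single oval.

(ii) By (i), one plane cuts $K$ in a disc and $V$ in a M\"obius band, and another does the opposite. The boundaries of both discs are non-trivial on $M$. Cutting $K$ along its disc gives a domain bounded by a sphere. Every embedded sphere in $\RP^3$ bounds a ball. The other side of our sphere contains the core of the M\"obius band, which is non-contractible in $\RP^3$, so the ball is the cut domain. Hence $K$ is a solid torus, and likewise $V$. It remains to apply the theorem of Bonahon and Otal \cite{BO}: all Heegaard tori of a lens space are isotopic.
\end{proof}

\section{Examples}\label{Ex}

We conclude with three examples showing that our hypotheses cannot be dropped.

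\medskip

{\bf A}. For $m=1,2,4,8$, E. Cartan \cite{Ca} constructed a cubic form $F$ on $\R^{3m+2}$ with the following property. For $0<\theta<\pi/3$, the level set $F=\cos3\theta$ in the unit sphere is a connected hypersurface with principal curvatures
$$
\cot\theta,\qquad\cot\left(\theta+\tfrac{\pi}{3}\right),\qquad\cot\left(\theta+\tfrac{2\pi}{3}\right),
$$
each of multiplicity $m$. For $\theta<\pi/6$, this hypersurface is $(m,2m)$-hyperbolic. Since $F$ is odd, it is disjoint from its antipode, and it projects to an embedded hypersurface in $\RP^{3m+1}$. The preimage of the latter in the sphere is disconnected, whereas that of the quadric (\ref{Quad}) is connected. So Theorem \ref{IsoThm} fails for $l=2k=2m$. The case $m=1$ is the Lorentzian exception in $\RP^4$.

\medskip

{\bf B}. Let $N\subset S^7$ be the preimage of an arbitrary closed connected hypersurface $\Sigma\subset S^4$ under the quaternionic Hopf map. The tangent space $T_xN$ is spanned by the vectors $xv$ and $\nu v$, where $v$ runs over the imaginary quaternions, and $d\nu(xv)=\nu v$. So $h$ vanishes on the first of these three-dimensional subspaces and pairs it non-degenerately with the second. Hence $N/\pm$ is a $(3,3)$-hyperbolic hypersurface in $\RP^7$. It is an $\RP^3$-bundle over $\Sigma$. Taking for $\Sigma$ connected sums of copies of $S^1\times S^2$, we get infinitely many topological types.

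\medskip

{\bf C}. It is essential that $M$ be embedded in the projective space, and not merely in the sphere. For $m\ge2$, consider the torus knot
$$
\gamma(t)=\tfrac1{\sqrt2}\bigl(e^{imt},e^{i(m+1)t}\bigr)\in S^3
$$
and the tube of radius $r=2/(2m+1)$ around it. The knot has constant curvature $\kappa=(2m+1)/(2m^2+2m+1)<r$. The principal curvatures of the tube are
$$
\cot r\qquad\text{and}\qquad-\frac{\sin r+\kappa\cos\phi\,\cos r}{\cos r-\kappa\cos\phi\,\sin r},
$$
where $\phi$ is the angle from the principal normal. They are finite and have opposite signs. Further,
$$
\langle\gamma(0),\gamma(t)\rangle=\cos\frac{(2m+1)t}{2}\,\cos\frac t2 .
$$
On $(0,\pi]$, this function is strictly decreasing until its first zero, and afterwards it does not exceed $\cos\frac{3\pi}{4m+2}$. So every double normal of the knot has length at least $\frac{3\pi}{4m+2}>2r$, and the tube is embedded. We obtain knotted hyperbolic tori in $S^3$. By Theorem \ref{SurfThm}, their images in $\RP^3$ are not embedded.

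\end{document}
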